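\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}

\title{\textbf{Sharp evaluation complexity bounds for derivative-free composite nonsmooth optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many evaluations of a smooth black-box map $F:\R^n\to\R^m$ are needed to find an $\epsilon$-approximate stationary point of $h(F(x))$, with $h$ convex and Lipschitz. The method TRFD of Davar and Grapiglia uses $\cO(n\epsilon^{-2})$ evaluations. We prove that the complexity of the problem is $\Theta(n\epsilon^{-2})$ for every $n\geq7$, every small $\epsilon$ and every nonconstant $h$, even for randomized methods. Earlier lower bounds of this order required $n\gtrsim\epsilon^{-2}\log(1/\epsilon)$. The proof also shows that gradient descent is optimal for smooth unconstrained problems already in $\R^7$. In contrast, the exponent $2$ is not optimal for $n\leq4$. We give deterministic methods with complexity $\cO(\log(1/\epsilon))$ and $\cO(\epsilon^{-1})$ for $n=1,2$, and randomized methods with complexity $\cO(\epsilon^{-3/2})$ and $\cO(\epsilon^{-88/45})$ for $n=3,4$. The cases $n=5,6$ remain open.
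\end{abstract}

\section{Introduction}

\subsection{Problem and Contributions}

Consider the problem
\begin{equation}\label{eq:problem}
\text{Minimize}\ f(x)\equiv h(F(x))\ \text{subject to}\ x\in\Omega .
\end{equation}
The closed convex set $\Omega\subset\R^n$ and the convex $L_h$-Lipschitz function $h:\R^m\to\R$ are known. The map $F:\R^n\to\R^m$ has an $L_J$-Lipschitz Jacobian, and only its exact values are available. Given a bound $\Gamma$ on $f(x_0)-\inf f$ and a tolerance $\epsilon>0$, we express evaluation counts in terms of
\[
Q=L_hL_J\Gamma\epsilon^{-2}.
\]

For model-based trust-region methods, Grapiglia, Yuan and Yuan \cite{GYY} and Garmanjani, J\'udice and Vicente \cite{GJV} obtained complexity bounds that are quadratic in $n$. Davar and Grapiglia \cite{DG} then proved that their finite-difference method TRFD reaches an $\epsilon$-approximate stationary point within $\cO(nQ)$ evaluations. We ask whether any method can do better.

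The known answers concern smooth problems ($m=1$, $h(z)=z$) in very high or very low dimension. Carmon et al.\ \cite{CDHS} showed that order $Q$ evaluations are necessary, even with derivatives, when $n$ grows polynomially with $Q$. Recently, Xia and Yuan \cite{XY} proved a lower bound of order $nQ$ for randomized derivative-free methods when $n\gtrsim Q\log Q$; see Peng, Tang and Jia \cite{PTJ} for deterministic methods in a similar range. None of these results applies when $n$ is fixed and $\epsilon\to0$. In that regime the complexity is logarithmic for $n=1$ \cite{CBS}, and Hollender and Zampetakis \cite{HZ} proved the bound $\cO(Q^{(n-1)/2})$, with a matching deterministic lower bound for $n=2$. They posed the case of fixed $n\geq3$ as an open problem. There, the bounds known to us leave the whole range between $Q^{1/2}$ and $Q$; see \cite{ZSS} for a recent account. Over the unit cube, Vavasis \cite{Vav} improved on $\epsilon^{-2}$ in every fixed dimension, and one might expect the same over $\R^n$.

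We show that this is false. For every $n\geq7$ and every nonconstant $h$, any randomized method needs at least
\begin{equation}\label{eq:main}
\nu\, nQ
\end{equation}
evaluations as soon as $Q\geq Q_0$, where $\nu,Q_0>0$ are absolute constants (Theorem \ref{thm:lower}). Thus the bound of \cite{DG} is the exact order of the complexity, jointly in $n$, $L_h$, $L_J$, $\Gamma$ and $\epsilon$, with no relation imposed between $n$ and $\epsilon$. We also find the exact order when stationarity is measured with any $p$-norm, $p\geq2$, and we show that order $Q$ evaluations remain necessary when Jacobians are available. For $n\leq4$ we lower the exponent of $Q$ in the bound of \cite{DG}, for arbitrary $h$ and $\Omega$. Table \ref{tab:summary} collects the results. As far as we know, those for $n=3$, $n=4$ and $n\geq7$ are new even for smooth unconstrained problems.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|l|c|}
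\hline
Dimension & Evaluations & Methods & Result\\ \hline
$n=1$ & $\cO(\log Q)$ & deterministic & Theorem \ref{thm:two}\\
$n=2$ & $\cO(Q^{1/2})$ & deterministic & Theorem \ref{thm:two}\\
$n=3$ & $\cO(Q^{3/4})$ & randomized & Theorem \ref{thm:three}\\
$n=4$ & $\cO(Q^{44/45})$ & randomized & Theorem \ref{thm:four}\\
$n\geq7$ & $\Theta(nQ)$ & deterministic or randomized & Corollary \ref{cor:theta}\\ \hline
\end{tabular}
\caption{Complexity of finding an $\epsilon$-approximate stationary point (Euclidean norm).}
\label{tab:summary}
\end{table}

We use several existing ideas. Hiding a descending path is the classical way to prove lower bounds for local search \cite{Ald,Aar,Vav,BM}, and Zhang \cite{Zha} reserves coordinates as a clock for that path. Wells with a moving center, and the reduction of an exact function value to one linear measurement, appear in \cite{XY}. What is new in our lower bound is a hierarchy of wells that conceals an arbitrarily deep valley in fixed dimension without losing a constant factor per level. Our methods combine trapping \cite{BM,HZ} with the sampling idea of Aldous \cite{Ald}. For $n\leq2$ the method is an adaptation of the parallel trap of \cite{HZ} to \eqref{eq:problem}.

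\subsection{Contents}

Section \ref{sec:aux} states the assumptions and collects basic tools. Section \ref{sec:lower} proves \eqref{eq:main}. Section \ref{sec:upper} contains the methods for $n\leq4$.

\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean norm and its operator norm, $B[x;\rho]$ for the closed Euclidean ball, and $a_+=\max\{a,0\}$. The letter $C$ and the symbols $\cO$, $\Theta$ stand for absolute constants, which may change from line to line.

\section{Assumptions and Auxiliary results}\label{sec:aux}

We work in the setting of \cite{DG}.

\medskip
\noindent\textbf{A1.} The set $\Omega\subset\R^n$ is closed and convex, and $x_0\in\Omega$.\\
\textbf{A2.} $F$ is differentiable and $\|J_F(x)-J_F(y)\|\leq L_J\|x-y\|$ for all $x,y\in\R^n$.\\
\textbf{A3.} $h$ is convex, and its smallest Euclidean Lipschitz constant is $L_h\in(0,\infty)$.\\
\textbf{A4.} $f(x)\geq f(x_0)-\Gamma$ for all $x\in\R^n$.
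\medskip

A \emph{method} knows all the data except $F$. It chooses each evaluation point in $\R^n$ as a measurable function of a random seed and of the earlier values. Only evaluations of $F$ are counted. In lower bounds we may assume that the method evaluates $F$ at its output and never stops.

For $p\in[1,\infty]$, $r>0$, $x\in\Omega$ and $A\in\R^{m\times n}$, the stationarity measures of \cite{DG} are
\[
\eta_{p,r}(x;A)=\frac1r\Big(f(x)-\min_{x+s\in\Omega,\ \|s\|_p\leq r}h(F(x)+As)\Big),\qquad \psi_{p,r}(x)=\eta_{p,r}(x;J_F(x)).
\]
The goal is a point with $\psi_{p,r}(x)\leq\epsilon$. We quote Lemmas 2.7, 2.9, 2.11 and Corollary 3.9 of \cite{DG}.

\begin{lemma}[\cite{DG}]\label{lem:DG}
Assume A1--A4.
\begin{itemize}
\item[(a)] If $A$ is the forward finite-difference Jacobian at $x$ with stepsize $\tau$, then $\|A-J_F(x)\|\leq L_J\sqrt n\,\tau/2$ and $|\psi_{2,r}(x)-\eta_{2,r}(x;A)|\leq L_hL_J\sqrt n\,\tau/2$.
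\item[(b)] $\psi_{p,r}(x)$ is nonincreasing in $r$.
\item[(c)] Let $Q\geq1$ and $r\geq\epsilon/(L_hL_J)$. Then TRFD with $p=2$, $\sigma=L_J$, $\Delta_0=\epsilon/(L_hL_J)$ and $\Delta_*=r$ reaches a point with $\psi_{2,r}\leq\epsilon$ within $\cO(nQ)$ evaluations.
\end{itemize}
\end{lemma}

The rest of this section is used only in Section \ref{sec:upper}, where $r\geq\epsilon/(L_hL_J)$. Measure $x$ in units of $\epsilon/(L_hL_J)$, $F$ in units of $\epsilon^2/(L_h^2L_J)$, and $f$ in units of $\epsilon^2/(L_hL_J)$. Then
\begin{equation}\label{eq:normal}
L_h=L_J=\epsilon=1,\qquad r\geq1,\qquad \Gamma=Q .
\end{equation}
A \emph{penalized objective} is a function $\Phi=f+\sum_i\mu_i\|\cdot-x_i\|$ with known points $x_i$ and known weights $\mu_i\geq0$ such that $\sum_i\mu_i\leq1/4$. The next lemma provides the two operations from which our methods are built.

\begin{lemma}\label{lem:ops}
Assume A1--A3 and \eqref{eq:normal}, and let $\Phi$ be a penalized objective. Each of the following can be done deterministically with at most $n+2$ evaluations.
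\begin{itemize}
\item[(a)] \emph{Probe.} Given a nonempty compact $K\subset\Omega$ of diameter at most $\rho$, find $x_K\in K$ and the value $\Phi(x_K)$, with $\Phi(x_K)\leq\min_K\Phi+2\rho^2$.
\item[(b)] \emph{Step.} Given $x\in\Omega$, either certify that $\psi_{2,r}(x)\leq1$, or move to $x+s\in\Omega$ such that $\Phi(x+\lambda s)\leq\Phi(x)-\lambda/8$ for all $\lambda\in[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
By A2 and A3,
\begin{equation}\label{eq:model}
|f(x+s)-h(F(x)+As)|\leq\tfrac12\|s\|^2+\|A-J_F(x)\|\,\|s\|.
\end{equation}
For (a), build $A$ at a point of $K$ with $\tau=\rho/\sqrt n$. The error in \eqref{eq:model} is then at most $\rho^2$ on $K$, so it suffices to minimize the model plus the penalty over $K$.

For (b), take $\tau=1/(4\sqrt n)$. If $\eta_{2,1/2}(x;A)\leq7/8$, Lemma \ref{lem:DG} gives $\psi_{2,r}(x)\leq\psi_{2,1/2}(x)\leq1$. Otherwise some feasible $s$ with $\|s\|\leq1/2$ decreases the model by $7/16$. Convexity of the model, \eqref{eq:model} and the bound on the weights give
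$\Phi(x+\lambda s)-\Phi(x)\leq\lambda(-\frac7{16}+\frac18+\frac1{16}+\frac18)=-\lambda/8$.
\end{proof}

Probing the empty set returns the value $+\infty$. Our methods stop as soon as a step certifies stationarity, and the following notion is used to force this.

\begin{definition}
A closed set $W\subset\Omega$ is a \emph{trap} for $(\Phi,x)$ if $x\in W$ and every continuous curve in $\{y\in\Omega:\Phi(y)\leq\Phi(x)\}$ that starts in $W$ stays in $W$.
\end{definition}

\begin{remark}\label{rem:trap}
Let $W$ be a trap for $(\Phi,x)$. It is also a trap for $(\Psi,y)$ whenever $\Psi\geq\Phi$, $y\in W$ and $\Psi(y)\leq\Phi(x)$. Successive steps from $x$ stay in $W$. Hence, if $\Phi\geq\Phi(x)-a$ on $W$, at most $8a+1$ steps lead to a certificate.
\end{remark}

Finally, we recall the observation behind the algorithm of Aldous \cite{Ald}.

\begin{lemma}\label{lem:sample}
From $N$ items with fixed scores, draw $M$ independent uniform samples. The expected number of items whose score is strictly below all sampled scores is at most $N/(M+1)$.
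\end{lemma}

\begin{proof}
By symmetry, one further sample is strictly the best with probability at most $1/(M+1)$.
\end{proof}

\section{A lower bound based on nested wells}\label{sec:lower}

Let $d=n-1\geq6$ and write points as $(t,y)\in\R\times\R^d$. We construct a function that decreases in $t$ along a narrow random valley and increases in $t$ away from it. The walls of the valley must then grow. A smooth wall of height $H$ has width of order at least $\sqrt H$, so a single wall would be easy to follow. We therefore split it into terraces. Terrace $j$ is a chain of rooms of length about $P_j$ and radius $R_j$, joined by narrow gates. Its floor is constant in $y$ and hides the lower terraces.

\subsection{Construction of the Hard Function}

Let $\Lambda$ be a power of two. It will be a large absolute constant, and the constants $C$ in this section do not depend on it. Put $P_0=\Lambda$, let $P_{j+1}$ be the least power of two with $P_{j+1}\geq P_j^{1.27}$, and set
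\[
R_j=P_j^{0.81},\qquad D_j=P_j^{0.98},\qquad w_j=P_j^{0.99},\qquad t_{j,k}=(k-\tfrac12)P_j\quad(k\in\mathbb Z).
\]
Since $0.81\cdot1.27>1$, for large $\Lambda$ each term of $R_j,D_j,w_j,P_j,R_{j+1}$ is at least $100$ times the previous one. Fix a $C^\infty$ function $\theta$ with $\theta=0$ on $(-\infty,0]$, $\theta=1$ on $[1,\infty)$ and $\theta'>0$ on $(0,1)$.

\paragraph{Centers.} Take independent random vectors $\xi_{j,k}\in\R^d$, for $j\geq0$ and $k\geq1$, and define $z_{j,k}$ as follows, with $z_{j,0}=0$.
\begin{itemize}
\item For $j=0$, the vector $z_{0,k}=\xi_{0,k}$ is uniform on the sphere of radius $D_0$ about the origin.
\item For $j\geq1$, put $a_j=D_j/\sqrt d$ and $\bar a_j=R_{j+1}/(4\sqrt d)$. The vector $\xi_{j,k}$ is uniform on $[-a_j,a_j]^d$, and $z_{j,k}=\phi_j(\xi_{j,1}+\dots+\xi_{j,k})$. Here $\phi_j$, applied coordinatewise, is the $4\bar a_j$-periodic triangle wave with slopes $\pm1$ that equals the identity on $[-\bar a_j,\bar a_j]$.
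\end{itemize}
In both cases $\|z_{j,k}\|\leq R_{j+1}/4$ and $\|z_{j,k}-z_{j,k-1}\|\leq2D_j$. Define
\[
q_j(t)=\sum_{k\geq1}\theta\Big(\frac{t-t_{j,k}}{w_j}\Big)(z_{j,k}-z_{j,k-1}),\qquad c_j(t)=\sum_{i\geq j}q_i(t).
\]
These sums are locally finite. The function $q_j$ varies only on the intervals $[t_{j,k},t_{j,k}+w_j]$, $k\geq1$, which we call the \emph{moves of level $j$}. Moreover,
\begin{equation}\label{eq:q}
\|q_j\|\leq R_{j+1}/4,\qquad\|q_j'\|\leq CP_j^{-0.01},\qquad\|q_j''\|\leq C/P_j .
\end{equation}

\paragraph{Wells and gates.} The \emph{well} with center $b(t)$ and radius $\rho(t)$ is
\[
V[b,\rho](t,y)=\theta\big(\|y-b(t)\|/\rho(t)-1\big).
\]
Let $\sigma_j=V[c_j,R_j]$ and $S_0=\sigma_0$. For $j\geq1$, the \emph{gates of level $j$} are the intervals $|t-t_{j,k}|\leq2w_j$, $k\in\mathbb Z$. Outside them put $S_j=\sigma_j$. Inside a gate, with $u=(t-t_{j,k})/w_j$, put
\[
S_j=\begin{cases}
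(1-\lambda)\sigma_j+\lambda\sigma_{j-1},&\lambda=\theta(u+2),\ \ -2\leq u\leq-1,\\
\sigma_{j-1},&-1\leq u\leq1,\\
V[(1-\lambda)c_{j-1}+\lambda c_j,\ (1-\lambda)R_{j-1}+\lambda R_j],&\lambda=\theta(u-1),\ \ 1\leq u\leq2.
\end{cases}
\]
Each $S_j$ is smooth, with values in $[0,1]$. From $\|c_{j-1}-c_j\|\leq R_j/4$ and $R_j\geq100R_{j-1}$ we get
\begin{align}
\sigma_j(t,y)>0&\ \Longrightarrow\ \sigma_i(t,y)=1\ \text{ for all } i<j,\label{eq:nest1}\\
\|y-c_j(t)\|\geq2R_j&\ \Longrightarrow\ \sigma_i(t,y)=S_i(t,y)=1\ \text{ for all } i\leq j.\label{eq:nest2}
\end{align}
For the third case in the definition of $S_i$, \eqref{eq:nest2} holds because $B[b;2\rho]$ is a convex combination of $B[c_{i-1};2R_{i-1}]$ and $B[c_i;2R_i]$, and so lies in the latter.

\paragraph{Heights.} Let $M_0=0$. For $j\geq1$ let $M_j(t)=t-t_{j,k}$ on $[t_{j,k},t_{j,k+1})$. Put $H_j=P_j+M_{j+1}-M_j$, so that $0<H_j\leq2P_{j+1}$ and $H_0\geq P_0$. Away from a discrete set of times, $H_0'=1$ and $H_j'=0$ for $j\geq1$. Given $T>0$, define
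\begin{equation}\label{eq:g}
g(t,y)=-t+\tfrac12(t-T)_+^2+2\sum_{j\geq0}H_j(t)S_j(t,y).
\end{equation}
We first check that $g$ is an admissible objective.

\begin{lemma}\label{lem:smooth}
If $\Lambda$ is large, then for every realization $g(0,0)=0$, $g\geq-T-\frac12$, and $\nabla g$ is $2$-Lipschitz.
\end{lemma}

\begin{proof}
If $|t|\leq P_j/4$ and $\|y\|\leq R_j$, then $c_j(t)=0$ and $S_j(t,y)=0$. So the sum in \eqref{eq:g} is locally finite and $g(0,0)=0$. The lower bound follows from $H_jS_j\geq0$. Next,
\[
\sum_{j\geq0}H_jS_j=\sum_{j\geq0}P_jS_j+\sum_{j\geq1}M_j(S_{j-1}-S_j).
\]
A jump time $t_{j,k}$ of $M_j$ is a multiple of $P_{j-1}$, so it lies outside the gates of level $j-1$. Near that time, $S_{j-1}=\sigma_{j-1}=S_j$. Hence the sum is smooth, and it suffices to bound its Hessian away from the jump times.

By \eqref{eq:q}, each well $V[b,\rho]$ that occurs in $S_j$, $j\geq1$, satisfies
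\begin{equation}\label{eq:speed}
\rho\geq R_{j-1},\qquad\|b'\|+2|\rho'|\leq C\Lambda^{-0.01}\leq\tfrac13,\qquad\|b''\|+|\rho''|\leq C/P_{j-1}.
\end{equation}
In the third case we used $b=c_j+(1-\lambda)q_{j-1}$, $|\lambda'|\leq C/w_j$ and $|\lambda''|\leq C/w_j^2$. The well equals $\theta(\|v\|-1)$ with $v=(y-b)/\rho$. Its first two derivatives in $v$ vanish unless $1\leq\|v\|\leq2$, and they are bounded independently of $d$. The chain rule gives $\|\nabla V\|\leq C/R_{j-1}$ and $\|\nabla^2V\|\leq C/R_{j-1}^2$. This includes $\sigma_0$, which occurs in $S_1$. As $w_j\geq R_{j-1}$, also $\|\nabla^2S_j\|\leq C/R_{j-1}^2$. Since $1.27^2<2\cdot0.81-0.007$, the Hessian of $2\sum_jH_jS_j$ has norm at most
\[
C\Big(\frac1{R_0}+\frac{P_1}{R_0^2}+\sum_{j\geq1}\frac{P_{j+1}}{R_{j-1}^2}\Big)\leq C\Lambda^{-0.007}\leq1 .\qedhere
\]
\end{proof}

The next lemma confines the approximate stationary points to the far end of the valley.

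\begin{lemma}\label{lem:grad}
If $\Lambda$ is large, there is $\gamma>0$, depending only on $\Lambda$, such that $\|\nabla g(t,y)\|\geq\gamma$ whenever $t\leq T$ or $\sigma_0(t,y)>3/4$.
\end{lemma}

\begin{proof}
By continuity we may ignore a discrete set of times. Let $e$ be the unit vector along $y-c_0(t)$, chosen arbitrarily if $y=c_0(t)$. By \eqref{eq:q}, $\|c_0-c_j\|\leq R_j/2$. So every well $V=V[b,\rho]$ in \eqref{eq:g} has $\|c_0-b\|\leq\rho/2$. Where $\nabla_yV\neq0$, it is a positive multiple of $y-b$, and $\|y-b\|\geq\rho$. There
\[
\langle y-b,y-c_0\rangle\geq\tfrac12\|y-b\|^2,\qquad\|y-c_0\|\leq\tfrac32\|y-b\|.
\]
Also $\partial_tV=-\langle\nabla_yV,\,b'+\rho'(y-b)/\rho\rangle$. With \eqref{eq:speed}, this yields
\begin{equation}\label{eq:cone}
|\partial_tV|\leq\tfrac13\|\nabla_yV\|\leq\langle\nabla_yV,e\rangle .
\end{equation}
The sum in \eqref{eq:g} is a combination of wells with nonnegative coefficients that depend only on $t$. The terms of $\partial_tg$ in which no well is differentiated add up to
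\[
E=-1+(t-T)_++2\sigma_0+\sum_{j\geq1}\alpha_j(t)(\sigma_{j-1}-\sigma_j),
\]
where $\alpha_j=2H_j\theta'(u+2)/w_j\geq0$ in the gates of level $j$ and $\alpha_j=0$ elsewhere. Summing \eqref{eq:cone} gives $|\partial_tg-E|\leq\langle\nabla_yg,e\rangle$. Hence $\|\nabla g\|\geq|E|/2$.

By \eqref{eq:nest1}, $\sigma_{j-1}\geq\sigma_j$. So $E\geq1/2$ if $\sigma_0>3/4$. Now let $\sigma_0\leq3/4$ and $t\leq T$. Then $\sigma_j=0$ for $j\geq1$, and $E=-1+(2+\alpha_1)\sigma_0$ with $\alpha_1\leq CP_2/w_1$. Thus $E\leq-1/2$ if $\sigma_0\leq\beta$, for some $\beta=\beta(\Lambda)\in(0,1/4]$. Finally, if $\beta\leq\sigma_0\leq3/4$, then \eqref{eq:cone} gives
\[
\|\nabla g\|\geq\langle\nabla_yg,e\rangle\geq2H_0\|\nabla_y\sigma_0\|\geq\frac{2P_0}{R_0}\min\{\theta'(u):\beta\leq\theta(u)\leq\tfrac34\}>0.\qedhere
\]
\end{proof}

\subsection{Information Revealed by Function Values}

A \emph{checkpoint} is a nonnegative multiple $s$ of $P_1$ such that $|s-t_{j,k}|\geq3w_j$ for all $j\geq0$ and $k\in\mathbb Z$. Checkpoints have positive density.

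\begin{lemma}\label{lem:count}
If $\Lambda$ is large, then $[0,X]$ contains at least $X/(2P_1)$ checkpoints, for every $X>0$.
\end{lemma}

\begin{proof}
The interval contains at least $X/P_1$ multiples of $P_1$. Pairs $(j,k)$ with $j\leq1$ or $k\leq0$ exclude none of them. For $j\geq2$ and $k\geq1$ we have $t_{j,k}-3w_j\geq kP_j/4$. So at most $4X/P_j$ indices $k$ matter, and each excludes at most $7w_j/P_1$ multiples. In total, at most $28(X/P_1)\sum_jP_j^{-0.01}\leq X/(2P_1)$ are excluded.
\end{proof}

Fix a checkpoint $s$. Let $\cF_s$ be the $\sigma$-field generated by the $\xi_{j,k}$ with $t_{j,k}<s$, and let $z^*=z_{0,s/P_0+1}$ be the next vector of level $0$. Relative to $s$, a point $(t,y)$ is \emph{near} if $t\leq s$ or $[s,t]$ contains no entire move. Otherwise it is \emph{far}, and its \emph{level} is the largest level $j$ of a move contained in $[s,t]$. A far point of level $j$ is a \emph{hit} if $\|y-c_j(t)\|\leq2R_j$. Since the moves of each level are periodic,
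\begin{equation}\label{eq:range}
t-s\leq P_0\ \text{ at near points},\qquad t-s\leq2P_{j+1}\ \text{ at far points of level }j.
\end{equation}
Except at hits, the values of $g$ can be predicted from very little information.

\begin{lemma}\label{lem:predict}
For each checkpoint $s\leq T-P_0$ there is a random function $\hat g_s$ with these properties.
\begin{itemize}
\item[(a)] At every point that is not a hit, $\hat g_s=g$ and $\|\nabla g\|\geq\gamma$.
\item[(b)] At far points and at points with $t\leq s$, the value of $\hat g_s$ is determined by $\cF_s$.
\item[(c)] At any other point it is determined by $\cF_s$ and one inner product $\langle v,z^*\rangle$, where $v$ is determined by $\cF_s$ and the point.
\end{itemize}
\end{lemma}

\begin{proof}
At near points put $\hat g_s=g$. Here $t\leq T$, so Lemma \ref{lem:grad} applies. For $t\leq s$, all centers are determined by $\cF_s$. For a near point with $t>s$, no gate meets $[s,t]$, since gates of level $i$ are at distance at least $w_i>P_0$ from $s$. So $S_i=\sigma_i$ and $c_i(t)=c_i(s)$ for $i\geq1$. Moreover $y-c_0(t)=v-\lambda z^*$, where $\lambda$ depends only on $t$ and $v$ is as in (c). Then $\|y-c_0(t)\|^2=\|v\|^2-2\lambda\langle v,z^*\rangle+\lambda^2D_0^2$, which proves (c).

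Let $(t,y)$ be far, of level $j$. By \eqref{eq:range}, no gate of level $i\geq j+2$ meets $[s,t]$, so $S_i(t,y)$ is determined by $\cF_s$ for those $i$. Let $t'$ be the first time $t_{j+1,k}$ after $s$. Then $t<t'+w_{j+1}$. If $t\leq t'$, then $c_{j+1}(t)=c_{j+1}(s)$, and $S_{j+1}$ is a convex combination of $\sigma_{j+1}$ and $\sigma_j$ with nonrandom weights. If $t>t'$, then $S_{j+1}=\sigma_j$. Define $\hat g_s(t,y)$ by \eqref{eq:g} with $\sigma_j,S_0,\dots,S_j$ replaced by $1$. This proves (b), and (a) follows from \eqref{eq:nest2} and Lemma \ref{lem:grad}.
\end{proof}

We now show that hits are rare, even when weighted by how far ahead they lie. This is where $d\geq6$ is used.

\begin{lemma}\label{lem:batch}
Let $s\leq T-P_0$ be a checkpoint and $1\leq N\leq d/2$. Suppose that $N$ points are chosen successively, each determined by $\cF_s$ and the values of $\hat g_s$ at the previous ones. Let $Z$ be the number of checkpoints $s'$ such that $s\leq s'<t$ for some hit $(t,y)$ among these points. If $\Lambda$ is large, then $\mathbb E Z\leq1/8$.
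\end{lemma}

\begin{proof}
\textbf{Case I: hits of level $j\geq1$.} Condition on $\cF_s$ and $z^*$, which fixes the $N$ points. Let $(t,y)$ be one of them, of level $j\geq1$, and let $\ell\geq1$ be the number of moves of level $j$ contained in $[s,t]$. Then $P_1/2\leq t-s\leq3\ell P_j$. We have
\[
q_j(t)=z_{j,k}+\lambda(z_{j,k+1}-z_{j,k}),
\]
where $k$ indexes the last of these moves and $\lambda\in[0,1]$ is fixed. The coordinates of $q_j(t)$ are conditionally independent. Consider one of them.

The corresponding coordinate $X$ of $\xi_{j,1}+\dots+\xi_{j,k}$ is a constant plus a sum of $\ell$ independent uniform variables on $[-a_j,a_j]$. Its density is log-concave, hence unimodal and at most the reciprocal $\sqrt{3}/(a_j\sqrt\ell)$ of the standard deviation \cite[Lemma 5.5]{LV}. The sum of a unimodal density over an arithmetic progression of difference $4\bar a_j$ is at most its maximum plus $1/(4\bar a_j)$. The preimage of a point under $\phi_j$ consists of at most two such progressions. So $\phi_j(X)$ has density at most
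\[
\Pi=\frac{2\sqrt3}{a_j\sqrt\ell}+\frac1{2\bar a_j}.
\]
Given $X$, the coordinate $Y$ of $z_{j,k+1}-z_{j,k}$ lies in $[-a_j,a_j]$ and has density at most $1/a_j$, because $a_j\leq\bar a_j$. Thus $(\phi_j(X),Y)$ has density at most $\Pi/a_j$, supported in $|Y|\leq a_j$. It follows that $\phi_j(X)+\lambda Y$ has density at most $2\Pi$.

A ball of radius $\rho$ in $\R^d$ has volume at most $(C\rho/\sqrt d)^d$. Since $c_j=q_j+c_{j+1}$ with conditionally independent summands, $(t,y)$ is a hit with probability at most $\omega^d$, where
\[
\omega=C\Big(\frac{R_j}{D_j\sqrt\ell}+\frac{R_j}{R_{j+1}}\Big)\leq C\big((\ell P_j)^{-0.17}+P_{j+1}^{-0.17}\big)\leq C(t-s)^{-0.17}.
\]
We used $0.81(1-1/1.27)>0.17$ and \eqref{eq:range}. For large $\Lambda$ we have $\omega\leq1/2$. The interval $[s,t)$ contains at most $t-s$ checkpoints, and
\[
(t-s)\,\omega^d\leq2^{6-d}(t-s)\,\omega^6\leq C2^{-d}(t-s)^{-0.02}\leq C2^{-d}\Lambda^{-0.02}.
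\]
Summing over the $N$ points, these hits contribute at most $C\Lambda^{-0.02}$ to $\mathbb EZ$.

\medskip
\noindent\textbf{Case II: hits of level $0$.} Here $t<s+P_1/2+w_1$, so only $s'=s$ is counted. The vector $q_0(t)$ is a convex combination of two of the $z_{0,k}$ with $s/P_0<k\leq(s+P_1)/P_0$. Charge the point to one that has weight $\lambda\geq1/2$.

Fix such a $k$, and condition on all the $\xi$'s except $z=z_{0,k}$. Associate a vector $v_i$ with the $i$-th point as follows. At a near point with $t>s$, take the vector from Lemma \ref{lem:predict}(c). At a point of level $0$ charged to $k$, define $v_i$ by $y-c_0(t)=\lambda(v_i-z)$; given the point, $v_i$ does not depend on $z$. Otherwise take $v_i=0$. Each $v_i$ is then a function of $\langle v_1,z\rangle,\dots,\langle v_{i-1},z\rangle$, and a hit charged to $k$ forces $\|v_i-z\|\leq4R_0$.

Apply Gram--Schmidt to the $v_i$, inserting a new orthogonal direction whenever $v_i$ adds none. This gives orthonormal $u_1,\dots,u_N$ whose span contains every $v_i$, with $u_i$ a function of $\langle u_1,z\rangle,\dots,\langle u_{i-1},z\rangle$. By induction, given the first $i$ inner products, the component of $z$ orthogonal to $u_1,\dots,u_i$ is uniform on a sphere in that orthogonal complement. So the $N$ inner products have the law of the first $N$ coordinates of $z$. Consequently $\zeta=\operatorname{dist}(z,\operatorname{span}\{u_i\})^2/D_0^2$ has the Beta$(\frac{d-N}2,\frac N2)$ distribution, and
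\[
\mathbb E\,\zeta^{-1}=\frac{d-2}{d-N-2}\leq4 .
\]
By Markov's inequality, a hit charged to $k$ occurs with probability at most $4(4R_0/D_0)^2=64\Lambda^{-0.34}$. There are $P_1/P_0\leq2\Lambda^{0.27}$ values of $k$. Altogether, $\mathbb EZ\leq C\Lambda^{-0.02}+128\Lambda^{-0.07}\leq1/8$.
\end{proof}

\subsection{Worst-Case Complexity Bound for $n\geq7$}

Fix $\Lambda$ so that the preceding lemmas hold. Then $P_1$ and $\gamma$ are absolute constants. Lemma \ref{lem:batch} does not apply directly to the run of a method, because each miss reveals something about later moves. We avoid this conditioning by simulating the method with predicted values and undoing its work whenever a prediction proves wrong.

\begin{lemma}\label{lem:run}
Let $n\geq7$ and $T\geq2P_0$. For any method that evaluates $g$, with probability at least $3/4$ each of the first $nT/(24P_1)$ evaluation points satisfies $\|\nabla g\|\geq\gamma$. If the oracle also returns $\nabla g$, the same holds for the first $T/(8P_1)$ points.
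\end{lemma}

\begin{proof}
Fix the random seed of the method, and let $N=\lfloor d/2\rfloor\geq n/3$. Let $s_1<\dots<s_I$ be the checkpoints in $[0,T/2]$. By Lemma \ref{lem:count}, $I\geq T/(4P_1)$. We maintain a list of points with recorded values, initially empty, in which each point is the choice of the method given the preceding records. For $i=1,\dots,I$, stage $i$ has two parts.
\begin{enumerate}
\item If some entry with $t\leq s_i$ has a record different from $g(t,y)$, correct the first such entry and delete all later entries.
\item Append the next $N$ points of the method, recording the values of $\hat g_{s_i}$.
\end{enumerate}
By Lemma \ref{lem:predict} and induction, the list is determined by $\cF_{s_i}$ after the first part, and by $\cF_{s_{i+1}}$ after the second if $i<I$. So Lemma \ref{lem:batch} applies to the points appended in each stage.

Call $s_i$ \emph{covered} if some stage $i'\leq i$ appended a hit relative to $s_{i'}$ with $t>s_i$. The expected number of covered checkpoints is at most $I/8$. Hence, with probability at least $3/4$, at least $I/2$ checkpoints are uncovered.

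Let $s_i$ be uncovered, and consider the list after stage $i$. Its entries with $t\leq s_i$ have correct records by construction. Its entries with $t>s_i$ were not hits when they were appended, so their records are also correct. By Lemmas \ref{lem:grad} and \ref{lem:predict}(a), all entries satisfy $\|\nabla g\|\geq\gamma$. This list is therefore an initial part of the true run, and no later stage alters it. Each uncovered checkpoint lengthens this initial part by at least $N$. At the last one its length is at least $NI/2\geq nT/(24P_1)$.

When gradients are returned, take $N=1$, so that the appended point is determined by $\cF_{s_i}$. At a near point record the true value and gradient, which are determined by $\cF_{s_i}$ and $z^*$. At a far point record the value and gradient of $\hat g_{s_i}$, using the right derivative in $t$. If the point is not a hit, neither are the nearby points $(t',y')$ with $t'\geq t$, so this record is correct. The rest of the argument is unchanged.
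\end{proof}

To cover all $p\geq2$ we use Kashin's theorem \cite{Kas}: for an absolute constant $\kappa>0$, each $\R^n$ has a subspace of dimension $\lceil n/2\rceil$ on which $\|v\|_1\geq\kappa\sqrt n\|v\|$. It is not needed for $p=2$. We can now prove the main result.

\begin{theorem}\label{thm:lower}
There are absolute constants $\nu>0$ and $Q_0\geq1$ with the following property. Let $n\geq7$, $m\geq1$, $p\in[2,\infty]$, $r>0$, $\Omega=\R^n$ and $Q\geq Q_0$, and let $h$ be any function satisfying A3. For every randomized method there is $F$ satisfying A2 and A4 such that, with probability at least $3/4$, we have $\psi_{p,r}>\epsilon$ at each of the first
\[
\nu\,n^{2-2/p}L_hL_J\Gamma\epsilon^{-2}
\]
evaluation points. If the oracle also returns $J_F$, the same holds with this number divided by $n$.
\end{theorem}

\begin{proof}
Let $p'$ be the conjugate exponent of $p$, $n_p=n^{1/2-1/p}$ and $n'=\max\{7,\lceil n/2\rceil\}$. We may assume $\kappa\leq13^{-1/2}$. There is $U\in\R^{n\times n'}$ with orthonormal columns such that $\|Uv\|_{p'}\geq\kappa n_p\|v\|$ for all $v$. This follows from Kashin's theorem and H\"older's inequality if $n\geq14$, and from $\|\cdot\|_{p'}\geq\|\cdot\|$ otherwise. Put
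\[
\lambda=\frac{8\epsilon}{\kappa\gamma n_pL_hL_J},\qquad T=\frac{\Gamma}{L_hL_J\lambda^2}=\frac{\kappa^2\gamma^2}{64}n_p^2Q,\qquad\varphi(x)=\frac{L_J\lambda^2}2\,g\Big(\frac{U^{\top}(x-x_0)}\lambda\Big),
\]
where $g$ is built in dimension $n'$. Choose $Q_0$ so that $T\geq2P_0$. By Lemma \ref{lem:smooth}, $\nabla\varphi$ is $L_J$-Lipschitz and $\varphi(x_0)-\inf\varphi\leq\Gamma/L_h$.

By A3, $h$ has a subgradient of norm at least $L_h/2$ at some point $\bar z$. Let $u$ be its direction, with $\|u\|=1$. By convexity, all slopes of $a\mapsto h(\bar z+au)$ on $[0,\infty)$ lie in $[L_h/2,L_h]$. Define
\[
F(x)=\bar z+\Big(\varphi(x)+\frac{\Gamma+4r\epsilon}{L_h}\Big)u .
\]
The coefficient of $u$ is always at least $4r\epsilon/L_h$, and A2 and A4 hold. In the linearization of $F$, a displacement with $\|s\|_p\leq r$ can lower this coefficient by any amount up to $r\|\nabla\varphi(x)\|_{p'}$. Hence
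\[
\psi_{p,r}(x)\geq\min\big\{\tfrac12L_h\|\nabla\varphi(x)\|_{p'},\,2\epsilon\big\}.
\]
By the choice of $\lambda$, the right-hand side equals $2\epsilon$ whenever $\|\nabla g\|\geq\gamma$ at $U^{\top}(x-x_0)/\lambda$. One evaluation of $F$ (and $J_F$) is simulated by one evaluation of $g$ (and $\nabla g$) at that point. Lemma \ref{lem:run} now gives the claim for the random map $F$, and averaging gives it for some fixed realization.
\end{proof}

Combining this with the upper bound of \cite{DG} determines the complexity.

\begin{corollary}\label{cor:theta}
Let $n\geq7$, $p\in[2,\infty]$, $Q\geq Q_0$ and $r\geq\epsilon/(L_hL_J)$, and fix any $h$ satisfying A3. Under A1--A4, the worst-case number of evaluations needed to reach $\psi_{p,r}\leq\epsilon$, either deterministically or with probability at least $1/2$, is $\Theta(n^{2-2/p}Q)$.
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{thm:lower}. Since $\|s\|\leq n_p\|s\|_p$, Lemma \ref{lem:DG}(b) gives $\psi_{p,r}\leq n_p\psi_{2,n_pr}\leq n_p\psi_{2,r}$. Now apply Lemma \ref{lem:DG}(c) with tolerance $\epsilon/n_p$.
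\end{proof}

Table \ref{tab:cases} compares the corollary with the bounds listed in \cite{DG} for L1 and Minimax problems.

\begin{table}[h]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
$h(z)$ & $L_h$ & $p$ & Bound in \cite{DG} & Complexity for $n\geq7$\\ \hline
$\|z\|_1$ & $\sqrt m$ & $2$ & $\cO(n\sqrt m)$ & $\Theta(n\sqrt m)$\\
$\|z\|_1$ & $\sqrt m$ & $\infty$ & $\cO(n^2m)$ & $\Theta(n^2\sqrt m)$\\
$\max_iz_i$ & $1$ & $2$ & $\cO(n)$ & $\Theta(n)$\\
$\max_iz_i$ & $1$ & $\infty$ & $\cO(n^2)$ & $\Theta(n^2)$\\ \hline
\end{tabular}
\caption{Numbers of evaluations, divided by $L_J\Gamma\epsilon^{-2}$.}
\label{tab:cases}
\end{table}

\section{Trapping methods based on finite differences}\label{sec:upper}

In this section we assume A1--A4, $Q\geq2$ and $r\geq\epsilon/(L_hL_J)$, and we use the normalization \eqref{eq:normal}. Since $n\leq4$, probes and steps cost $\cO(1)$ evaluations. Every method returns a point with a certificate that $\psi_{2,r}\leq\epsilon$, so randomness affects only the cost.

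\subsection{Worst-Case Complexity Bound for $n\leq2$}

In these dimensions it is cheap to probe a whole cross-section of a box.

\begin{theorem}\label{thm:two}
A deterministic method finds a point with $\psi_{2,r}\leq\epsilon$ using $\cO(\log Q)$ evaluations if $n=1$, and $\cO(Q^{1/2})$ evaluations if $n=2$.
\end{theorem}

\begin{proof}
We maintain a box $X$, a penalized objective $\Phi$ and a point $x\in X\cap\Omega$ such that $\Phi>\Phi(x)$ on $\Omega\cap\partial X$. Then $X\cap\Omega$ is a trap. By A4 we may start with $x_0$, $\Phi=f+\frac18\|\cdot-x_0\|$ and the cube of side $18Q$ centered at $x_0$.

At iteration $i\geq1$, let $\mu_i=1/(16i^2)$ and let $\ell_i$ be the longest side of $X$. Take the two cross-sections that trisect this side. Split their feasible parts into pieces of diameter at most $(\mu_i\ell_i/14)^{1/2}$ and probe each piece. Let $x'$ be the best among $x$ and the points found. On both sections, $\Phi\geq\Phi(x')-\mu_i\ell_i/7$ at feasible points. One section is at distance at least $\ell_i/6$ from $x'$, so on its feasible part $\Phi'=\Phi+\mu_i\|\cdot-x'\|$ exceeds $\Phi'(x')$. Cut $X$ there and keep the part containing $x'$. The invariant holds for $(\Phi',x')$, and $\frac18+\sum_i\mu_i<\frac14$.

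The longest side is multiplied by at most $2/3$ every $n$ iterations, so it is at most $1$ after $\cO(\log Q)$ iterations. Then probe $X\cap\Omega$ and keep the better of the result and $x$. By Remark \ref{rem:trap}, $\cO(1)$ steps give a certificate. Iteration $i$ costs $\cO(1)$ if $n=1$ and $\cO(i\sqrt{\ell_i})$ if $n=2$. Summing proves the bounds.
\end{proof}

\subsection{Worst-Case Complexity Bound for $n=3$}

Here random sampling first makes the sublevel set small, and we then explore one of its components on a grid. Let $\delta_i=2Q\cdot16^{-i}$ and $\mu_i=1/(8(i+1)^2)$, so that $\sum_{i\geq0}\mu_i<1/4$.

\begin{mdframed}
\noindent\textbf{Algorithm 1: Descend$(i,\Phi,W,x)$}, where $W$ is a trap for $(\Phi,x)$.

\smallskip
\noindent\textbf{Step 0.} If $\delta_i\leq1$, take $8$ steps from $x$ and return the last point.

\smallskip
\noindent\textbf{Step 1.} Let $\Psi=\Phi+\mu_i\|\cdot-x\|$. Tile $\R^3$ by a grid of closed cubes of diameter $\sqrt{\delta_{i+1}}/2$, and call their nonempty intersections with $W$ \emph{cells}. Let $\mathcal C$ be the set of cells meeting $B[x;\delta_i/\mu_i]$. Probe $\lceil|\mathcal C|^{1/2}\rceil$ independent uniform cells of $\mathcal C$ for $\Psi$. Let $y$ be the best among $x$ and the points found. Call a cell $K$ \emph{low} if $\Psi(x_K)<\Psi(y)$.

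\smallskip
\noindent\textbf{Step 2.} Let $y'=\mathrm{Descend}(i+1,\Psi,W,y)$.

\smallskip
\noindent\textbf{Step 3.} Probe and collect a cell containing $y'$. Repeatedly probe the cells that intersect a collected cell, and collect those that are low. As soon as a cell $K\notin\mathcal C$ is collected, return $x_K$.

\smallskip
\noindent\textbf{Step 4.} Let $W'$ be the union of the collected cells, and let $z$ be the best among $y'$ and their points $x_K$. Call $\mathrm{Descend}(i+1,\Psi,W',z)$.
\end{mdframed}

\begin{lemma}\label{lem:descend}
Algorithm 1 either stops with a certificate or returns a point of $W$ at which $\Phi\leq\Phi(x)-\delta_i$.
\end{lemma}

\begin{proof}
We use downward induction on $i$. Step 0 is covered by Lemma \ref{lem:ops}(b), and the call in Step 2 is valid by Remark \ref{rem:trap}. If it returns, then $\Psi(y')\leq\Psi(y)-\delta_{i+1}$. Probes have error at most $\delta_{i+1}/2$, so every cell containing a point with $\Psi\leq\Psi(y')$ is low. In particular all collected cells are low, and a point returned in Step 3 satisfies
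\[
\Phi(x_K)=\Psi(x_K)-\mu_i\|x_K-x\|\leq\Phi(x)-\delta_i .
\]
Suppose that Step 4 is reached. A feasible curve in $\{\Psi\leq\Psi(y')\}$ that starts in $W'$ stays in $W$. Whenever it is at a point of $W'$, all cells containing that point are low and intersect a collected cell, so they have been collected. They cover a neighborhood of the point in $W$. Hence the curve stays in $W'$, and $W'$ is a trap for $(\Psi,z)$. On $W'$ we have $\Psi\geq\Psi(z)-\delta_{i+1}/2$. So the last call cannot return a point, and it stops with a certificate.
\end{proof}

\begin{theorem}\label{thm:three}
If $n=3$, then $\mathrm{Descend}(0,f,\Omega,x_0)$ finds a point with $\psi_{2,r}\leq\epsilon$ using $\cO(Q^{3/4})$ evaluations in expectation.
\end{theorem}

\begin{proof}
Since $\delta_0>Q$, A4 and Lemma \ref{lem:descend} force a certificate. At depth $i$ we have $|\mathcal C|=\cO((i+1)^6\delta_i^{3/2})$. By Lemma \ref{lem:sample}, $\mathcal C$ contains at most $|\mathcal C|^{1/2}$ low cells in expectation. So a call at depth $i$ has expected cost $\cO((i+1)^3\delta_i^{3/4})$, apart from its recursive calls. There are at most $2^i$ such calls, and
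\[
\sum_{i\geq0}2^i(i+1)^3\delta_i^{3/4}=(2Q)^{3/4}\sum_{i\geq0}(i+1)^34^{-i}=\cO(Q^{3/4}).\qedhere
\]
\end{proof}

\subsection{Worst-Case Complexity Bound for $n=4$}

For $n=4$ the preceding argument gives only $\cO(Q)$. We save a power of $Q$ by examining just the boundaries of the cubes at fine resolution. We have not tried to optimize the exponent.

\begin{theorem}\label{thm:four}
If $n=4$, a randomized method finds a point with $\psi_{2,r}\leq\epsilon$ using $\cO(Q^{44/45})$ evaluations in expectation.
\end{theorem}

\begin{proof}
Let $u=Q^{1/45}$ and $\Phi=f+\frac18\|\cdot-x_0\|$. Fix a grid of closed cubes of diameter $u^{22}$. Probing a set means probing its intersection with $\Omega$.

\smallskip
\noindent\textbf{Preparation.} Probe for $\Phi$ a random sample of $\lceil u^{44}\rceil$ of the $\cO(u^{92})$ cubes that meet $B[x_0;8Q]$. Let $y_0$ be the best among $x_0$ and the points found. Call a cube \emph{low} if its probe value is less than $\Phi(y_0)$. By A4 every low cube meets this ball. By Lemma \ref{lem:sample}, the number $N$ of low cubes has expectation $\cO(u^{48})$. Take $\lceil24u^{44}\rceil$ steps from $y_0$, reaching a point $x$. Probes have error at most $2u^{44}$, so every cube containing a feasible point with $\Phi\leq\Phi(x)$ is low.

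We now run phases, each of which either gives a certificate or replaces $x$ by a point where $\Phi$ is smaller by at least $u^{37}$. By A4 there are at most $u^8+1$ phases.

\smallskip
\noindent\textbf{One phase.} Let $\Psi=\Phi+\frac18\|\cdot-x\|$. To \emph{inspect} a cube, probe it for $\Phi$. If it is not low, its score is $+\infty$. Otherwise split its boundary into $\cO(u^{12})$ pieces of diameter at most $u^{18}$ and probe them for $\Psi$. The score is then the least value found.

Let $\mathcal C$ be the set of the $\Theta(u^{60})$ cubes that meet $B[x;8u^{37}]$. Inspect a random sample of $\lceil u^{36}\rceil$ of them. Let $y$ be the best for $\Psi$ among $x$ and the boundary points found. Call a cube \emph{open} if its score is less than $\Psi(y)$. Take $\lceil24u^{36}\rceil$ steps for $\Psi$ from $y$, reaching $y'$. Every cube whose boundary contains a feasible point with $\Psi\leq\Psi(y')$ is now low and open.

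Inspect and collect a cube containing $y'$; this cube is low. Repeatedly inspect the cubes that intersect a collected cube, and collect the open ones. If an open cube outside $\mathcal C$ appears, its best boundary point $x'$ satisfies $\Phi(x')\leq\Phi(x)-u^{37}$, and the phase ends.

Otherwise, let $W$ be the feasible part of the union of the collected cubes. A point shared by two cubes lies on both boundaries. So, as in Lemma \ref{lem:descend}, $W$ is a trap for $(\Psi,y')$. Move to the best among $y'$ and the boundary points found in collected cubes, and take $\lceil24u^{36}\rceil$ steps. The resulting point $z\in W$ has smaller $\Psi$ than every feasible boundary point of every collected cube. Thus the feasible part of a collected cube containing $z$ is a trap for $(\Psi,z)$. Probe it in $\cO(u^{16})$ pieces of diameter at most $u^{18}$, and move to the best among $z$ and the points found. By Remark \ref{rem:trap}, $\cO(u^{36})$ further steps give a certificate.

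\smallskip
\noindent\textbf{Cost.} Given the past, the sample in a phase has expected cost $\cO(u^{36}(1+u^{12}N/u^{60}))$. By Lemma \ref{lem:sample}, $\mathcal C$ contains $\cO(u^{24})$ open cubes in expectation, so the rest of the phase has expected cost $\cO(u^{36})$. Including the preparation, the expected total is
\[
\cO\big(u^{44}+u^8u^{36}(1+u^{-48}\,\mathbb EN)\big)=\cO(u^{44}).\qedhere
\]
\end{proof}

\section{Conclusion}

For every $n\geq7$, the evaluation complexity of derivative-free composite optimization in the Euclidean norm is $\Theta(nL_hL_J\Gamma\epsilon^{-2})$ at all small tolerances. TRFD attains this order, and neither randomization nor the structure of a particular $h$ can reduce it. For $n\leq4$, finite-difference methods with a smaller exponent exist. The least dimension in which randomized methods need order $\epsilon^{-2}$ evaluations is therefore $5$, $6$ or $7$. We do not know which, and the deterministic complexity for $3\leq n\leq6$ is also open. These results concern orders of evaluation counts. The constant $\nu$ given by our proof is extremely small, and we have not bounded the arithmetic cost of the methods in Section \ref{sec:upper}.

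\end{document}
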